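# Matching measure, monomer correlations and the smallest roots of the matching polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for $d\ge3$ the matching measure of $\mathbb Z^d$ has a positive density $\Sigma/\pi$ at the origin. On a torus with $N$ vertices, the $k$-th positive root of the matching polynomial is then asymptotic to $j_{0,k}/(\Sigma N)$ for every $k=o(N)$, where $j_{0,k}$ is the $k$-th zero of the Bessel function $J_0$. In particular, the Leutwyler–Smilga finite-size formula holds for the monomer-dimer model.

We also prove that the monomer correlations of the dimer model have a thermodynamic limit, and that the monomer-monomer correlation tends to $\Sigma^2$ in every direction. Only upper and lower bounds were known for these quantities.

## 1. Introduction

Our goal is to show that the matching measure of $\mathbb Z^d$ locates the smallest roots of the matching polynomial one by one, and gives the long-distance limit of the monomer correlations. Throughout, $d\ge3$.

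For a finite graph $G$, let $m_k(G)$ count the matchings with $k$ edges, and put
$$\mu(G,x)=\sum_k(-1)^km_k(G)x^{|G|-2k},\qquad Z(G,\eta)=\sum_km_k(G)\eta^{|G|-2k}.$$
The *matching measure* $\rho_G$ is the uniform distribution on the roots of $\mu(G,x)$. Let $G_L=(\mathbb Z/L\mathbb Z)^d$ with $L\ge4$ even, and write $N=L^d=2n$. Abért, Csikvári and Hubai [2] showed that $\rho_{G_L}$ converges weakly to the spectral measure $\rho$ of the tree of self-avoiding walks of $\mathbb Z^d$, and expressed the free energy as an integral against $\rho$. Weak convergence does not see the roots of size $1/N$. These are the roots that control matchings with boundedly many uncovered vertices.

**Definition 1.1.** Let $A$ and $B$ be the sets of even and odd vertices. A finite set $S$ has *charge* $q(S)=|S\cap A|-|S\cap B|$, and is *neutral* if $q(S)=0$. Its *monomer correlation* is
$$\phi_{L,\eta}(S)=Z(G_L-S,\eta)/Z(G_L,\eta).$$

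One constant governs all our results.

**Theorem 1.2.** *The limit $\Sigma=\pi\lim_{\varepsilon\to0}\rho([-\varepsilon,\varepsilon])/(2\varepsilon)$ exists and is positive.*

**Theorem 1.3.** *There is a function $\phi$ on the finite subsets of $\mathbb Z^d$ with the following properties.*

*(a) Let $L\to\infty$ and $\eta\to0$. If $S$ is neutral (in which case $\eta=0$ is allowed), or if $N\eta\to\infty$, then $\phi_{L,\eta}(S)\to\phi(S)$.*

*(b) We have $\phi(\{v\})=\Sigma$, and $\phi(S\cup\{x\})\to\Sigma\,\phi(S)$ as $|x|\to\infty$.*

*(c) If $\mathbb Z^d-S$ has a perfect matching, then $\phi(S)>0$.*

In particular, in the pure dimer model,
$$\lim_{|x|\to\infty,\ x\in B}\ \lim_{L\to\infty}\phi_{L,0}(\{0,x\})=\Sigma^2 .$$

Let $I_q$ be the modified Bessel function, and $j_{q,k}$ the $k$-th positive zero of $J_q$.

**Theorem 1.4.** *Let $S$ be a finite, possibly empty, set such that $\mathbb Z^d-S$ has a perfect matching, and let $q=|q(S)|$. Then, locally uniformly in $x\in\mathbb C$,*
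$$\lim_{L\to\infty}\frac{Z(G_L-S,x/N)}{Z(G_L,0)}=\phi(S)\,I_q(\Sigma x).\tag{1.1}$$
*If $z_1\le z_2\le\cdots$ are the positive roots of $\mu(G_L-S,x)$, then for every sequence $k=k(L)=o(N)$,*
$$z_k=(1+o(1))\,\frac{j_{q,k}}{\Sigma N}.$$

For example, $m_{n-k}(G_L)/m_n(G_L)\sim(\Sigma n)^{2k}/k!^2$ for each fixed $k$.

These statements have long been expected. The monomer-dimer model is the strong coupling limit of lattice electrodynamics with staggered fermions [16]. In that setting (1.1) is the formula that Leutwyler and Smilga [13] derived from effective field theory, and the link between $\Sigma$ and a density of roots parallels the Banks–Casher relation [3]. For complete bipartite graphs, the analogue of (1.1) is the Mehler–Heine formula for Laguerre polynomials. Huse, Krauth, Moessner and Sondhi [10] predicted that the monomer-monomer correlation on $\mathbb Z^3$ tends to a nonzero constant.

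The earlier rigorous results on these quantities are inequalities. Kenyon, Randall and Sinclair [11] proved $m_{n-1}/m_n\le n^2$. Csikvári [6] proved $z_k\ge ck/N$ and $\rho([-\varepsilon,\varepsilon])\le C\varepsilon$. Salmhofer and Seiler [17] proved symmetry breaking and long-range order for $d\ge4$. Taggi [20] bounded the monomer-monomer correlation from below for $d\ge3$, on average and along the axes, and Klippel, Taggi and Wu [12] treated more general weights. To our knowledge, neither the existence of the limits above nor their expression through a single constant was known.

We follow the principle of [2]: show that a quantity depends only on the local limit, and then read it off from $\rho$. The matching measure enters twice. Its logarithmic integral is the maximal entropy, which lets us compare ensembles with different numbers of monomers. Its Poisson integral then identifies $\Sigma$.

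Several tools come from elsewhere. Reflection positivity is used as in [7, 8, 17, 20]. Reorienting infinite paths without loss of entropy, and patching by Hall's theorem, are ideas of Sheffield [19] and of Chandgotia, Sheffield and Wolfram [5]. Our comparison of the two ends of a path resembles the indistinguishability argument of Lyons and Schramm [14]. Creating monomers by switching along a path goes back to [11].

We obtain no rates of convergence. Csikvári [6] conjectured that $\rho$ has a density bounded below on a neighbourhood of $0$; Theorem 1.2 concerns only the point $0$.

Section 2 collects the facts on the matching measure and the correlation inequalities. Section 3 shows that all ensembles with few monomers have the same local limit. In Section 4 we construct $\phi$, and in Section 5 we finish the proofs of the three theorems.

## 2. Matching measure and monomer correlations

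### 2.1. Notations

The following dictionary may help the reader.

| This paper | Statistical mechanics | Gauge theory |
|---|---|---|
| $\eta$ | monomer activity | fermion mass |
| $q(S)$ | net monomer charge | index |
| $\Sigma$ | order parameter | chiral condensate |

We always take $0\le\eta\le1$. In an edge $ab$ we have $a\in A$ and $b\in B$. We put $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, and $c,C$ are positive constants that may change from line to line.

We write $\phi_{L,\eta}(S,v_1,\dots,v_k)$ for $\phi_{L,\eta}(S\cup\{v_1,\dots,v_k\})$, with value $0$ if a vertex is repeated. The average of $\phi_{L,\eta}(S,a_1,\dots,a_i,b_1,\dots,b_j)$ over independent uniform even vertices $a_l$ and odd vertices $b_l$ of $G_L$ is denoted by $\phi_{L,\eta}(S;i,j)$.

The measure $\nu^S=\nu^S_{L,\eta}$ gives weight $\eta^u/Z(G_L,\eta)$ to a matching of $G_L-S$ with $u$ uncovered vertices. Its total mass is $\phi_{L,\eta}(S)$.

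### 2.2. Matching measure and entropy

**Theorem 2.1.** *(a) [9] The roots of $\mu(G,x)$ are real and bounded in terms of the maximal degree. The roots of $\mu(G-v,x)$ interlace them.*

*(b) [1, 2] For growing cubes or tori $G$, the measures $\rho_G$ converge weakly to $\rho$.*

*(c) [6] We have $\lambda_L:=\frac1N\ln Z(G_L,0)\to\lambda:=\int\ln|z|\,d\rho(z)$.*

*(d) [18] We have $\lambda_L\ge\frac12\ln(2d/e)$.*

By part (a),
$$Z(G,\eta)=\prod_{\mu(G,z)=0}(\eta^2+z^2)^{1/2}.\tag{2.1}$$

A *pattern* on a cube $\Lambda$ is a set of disjoint edges which all meet $\Lambda$ and together cover it.

**Lemma 2.2.** *A cube $\Lambda$ has at most $e^{(\lambda+o(1))|\Lambda|}$ patterns.*

*Proof.* The edges leaving $\Lambda$ can be chosen in $e^{o(|\Lambda|)}$ ways. The other edges form a matching of $\Lambda$ with $o(|\Lambda|)$ uncovered vertices. So for fixed $\eta>0$ there are at most $e^{o(|\Lambda|)}Z(\Lambda,\eta)$ patterns. By (2.1) and Theorem 2.1(b),
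$$\frac{\ln Z(\Lambda,\eta)}{|\Lambda|}\to\frac12\int\ln(\eta^2+z^2)\,d\rho(z).$$
The right side decreases to $\lambda$ as $\eta\to0$. ∎

### 2.3. Reflection positivity

Take commuting variables $\sigma_v$ with $\sigma_v^2=0$, and put $\sigma_S=\prod_{v\in S}\sigma_v$. Define linear functionals by
$$[\sigma_S]=\eta^{N-|S|},\qquad \langle F\rangle=\frac1{Z(G_L,\eta)}\Big[F\prod_{ab}(1+\sigma_a\sigma_b)\Big].$$
Then $\langle\sigma_S\rangle=\phi_{L,\eta}(S)$. The next lemma is a form of the chessboard estimate [7].

**Lemma 2.3.** *For complex $2\times2$ matrices $U^{ab}$ with operator norms $\|U^{ab}\|$,*
$$\Big|\Big[\sigma_S\prod_{ab}\sum_{i,j\in\{0,1\}}U^{ab}_{ij}\sigma_a^i\sigma_b^j\Big]\Big|\le Z(G_L,\eta)^{1-|S|/N}\prod_{ab}\|U^{ab}\|.$$

*Proof.* Among all $S$ and all matrices of norm at most $1$, maximize the left side divided by $Z(G_L,\eta)^{1-|S|/N}$.

Cut the torus into halves by two opposite hyperplanes lying between vertices. Expanding the factors of the crossing edges writes the quotient as $|u^T(\bigotimes U^{ab})v|\le\|u\|\|v\|$, where $u$ and $v$ each depend on one half only. Here $\|u\|^2$ is the quotient for the data obtained by reflecting the first half, conjugating the reflected matrices, and putting identity matrices on the crossing edges. The same holds for $\|v\|^2$. So both reflected choices are again maximizers.

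Repeated reflections spread the status of one vertex, and the identity matrices, over a box whose sides can be doubled until it fills the torus. Thus some maximizer has only identity matrices, and has $S$ empty or equal to the whole torus. In both cases the quotient is $1$. ∎

**Proposition 2.4.** *(a) We have $\phi_{L,\eta}(S)\le e^{-\lambda_L|S|}\le1$.*

*(b) For all $L,\eta,S$ and every nonempty set $X$ of even vertices of $G_L$,*
$$\Big|\frac1{|X|}\sum_{a\in X}\phi_{L,\eta}(S,a)-\phi_{L,\eta}(S;1,0)\Big|\le C_d\,|X|^{1/d-1/2}.$$
*The same holds for odd vertices.*

*(c) [17, 20] We have $\liminf_L\phi_{L,0}(\emptyset;1,1)>0$.*

*Proof.* (a) Use identity matrices in Lemma 2.3.

(b) Let $f=1_X/|X|-1_A/n$. Solve $\Delta h=f$, where $\Delta$ is the nonnegative graph Laplacian, and put $\theta_{ab}=h(a)-h(b)$. We have $|\hat f|\le2$ and $\|f\|_2^2\le1/|X|$. Splitting the Fourier sum at $|p|=|X|^{-1/d}$ gives
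$$\|\theta\|_2^2=\sum_v f(v)h(v)\le C|X|^{2/d-1}.$$
As $f$ vanishes on $B$, for every $z\in\mathbb C$ we have
$$\sum_{ab}\theta_{ab}(z\sigma_a-\bar z\sigma_b)=z\sum_af(a)\sigma_a.$$
Moreover,
$$e^{t\sigma_a-\bar t\sigma_b}(1+\sigma_a\sigma_b)=1+t\sigma_a-\bar t\sigma_b+(1-|t|^2)\sigma_a\sigma_b,$$
and this corresponds to a matrix of norm at most $\sqrt{1+|t|^2}+|t|^2\le e^{2|t|^2}$. So Lemma 2.3 bounds the polynomial $z\mapsto\langle\sigma_S\exp(z\sum f(a)\sigma_a)\rangle$ by $\exp(2|z|^2\|\theta\|_2^2)$. By Cauchy's estimate, its linear coefficient has modulus at most $e^2\|\theta\|_2$.

(c) We include a short proof. Take $\eta=0$, $S=\emptyset$, any real function $h$, and $\theta_{ab}=h(a)-h(b)$. Apply Lemma 2.3 to the rotation matrices given by
$$(1+\sigma_a\sigma_b)\big(\cos t\theta_{ab}+(\sigma_a-\sigma_b)\sin t\theta_{ab}\big).$$
The coefficient of $t^2$ must be nonpositive. Since $\langle(\sigma_a-\sigma_b)^2\rangle=-1/d$, this says
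$$\Big\langle\Big(\sum_v\Delta h(v)\,\sigma_v\Big)^2\Big\rangle\le\Big(1-\frac1d\Big)\|\theta\|_2^2.$$
Let $\hat\phi$ be the Fourier transform of $x\mapsto\langle\sigma_0\sigma_x\rangle$, and let $P(p)=\frac1d\sum_i\cos p_i$. We obtain $2d\,\hat\phi(p)\le(1-\frac1d)/(1-P(p))$ for $p\neq0$.

Both $\hat\phi$ and $P$ change sign under the shift by $(\pi,\dots,\pi)$, and $\frac1N\sum_p\hat\phi(p)P(p)=\frac1{2d}$. The modes $0$ and $(\pi,\dots,\pi)$ contribute $\phi_{L,0}(\emptyset;1,1)$ to this sum. Hence, with normalized Lebesgue measure,
$$\liminf_L 2d\,\phi_{L,0}(\emptyset;1,1)\ge1-\Big(1-\frac1d\Big)\int\frac{|P|}{1-|P|}\ge1-\Big(1-\frac1d\Big)\Big(\frac1{\sqrt{2d}}+2r_d\Big).$$
Here $r_d=\int P^2/(1-P^2)$ is the expected number of returns of simple random walk. The bound is positive, because $r_3<0.52$ and $r_d\le r_4<0.24$ for $d\ge4$. ∎

## 3. Limit states

A *state* is a probability measure on the perfect matchings of $\mathbb Z^d$ that is invariant under even translations. By Lemma 2.2 its entropy per vertex is at most $\lambda$. We call it *maximal* if equality holds. For invariant measures on pairs of perfect matchings we use the same word, with $2\lambda$ in place of $\lambda$. Almost all ergodic components of a maximal state are maximal.

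By the Lanford–Ruelle theorem (see [15]), a measure of maximal entropy on a subshift of finite type is *Gibbs*: bijections that change only finitely many coordinates preserve it. So maximal states, of single matchings or of pairs, are Gibbs.

**Definition 3.1.** Let $L\to\infty$ and $\eta\to0$. Let $T=T_L$ have bounded size, with $\phi_{L,\eta}(T)$ bounded below. Normalize $\nu^T_{L,\eta}$ and translate it by a uniform even vector. Any subsequential local limit is called a *limit state*.

By Proposition 2.4(a), the $\nu^T$-weight of leaving a given vertex outside $T$ uncovered is at most $\eta$. For a cube $\Lambda$ disjoint from $T$,
$$\nu^T(\text{a given pattern on }\Lambda)\le e^{-\lambda_L|\Lambda|}.\tag{3.1}$$
So a limit state lives on perfect matchings and gives each pattern probability at most $Ce^{-\lambda|\Lambda|}$. It is therefore maximal.

### 3.1. Patching

Let $M$ be a matching of $\mathbb Z^d$ with finitely many uncovered vertices. Direct the edges of $M$ from $B$ to $A$, and all other edges from $A$ to $B$. A *barrier* is an infinite set $K$ with infinite complement such that all but finitely many of its boundary edges point into $K$. We call $M$ *flexible* if it has no barrier.

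Write $M(a)$ for the partner of $a$. We say that $M$ has *flux* $s$ if for every cube $Q\subset\mathbb R^d$,
$$\sum_{a\in A\cap rQ}(M(a)-a-s)=o(r^d)\qquad(r\to\infty).$$

**Lemma 3.2.** *If $M$ has flux $s$ with $|s|_1<1$, then $M$ is flexible.*

*Proof.* Choose $w_i^\pm>0$ with total sum $1$ and $w_i^+-w_i^-=s_i$. Give the edge from $a$ to $a\pm e_i$ the weight $w_i^\pm$, and put $\Phi=w-1_M$. Read as a flow from $A$ to $B$, the function $\Phi$ sends at least $c$ along every directed edge. It is divergence-free outside a finite set.

Suppose $K$ is a barrier, and let $0\le\chi\le1$ have finite support. Summing $\Phi$ against the gradient of $\chi1_K$ gives
$$c\sum_{ab\in\partial K}\chi(b)\le\Big|\sum_{ab}\Phi(ab)1_K(a)\big(\chi(b)-\chi(a)\big)\Big|+C.\tag{3.2}$$
The same holds with $K^c$ on the right side.

Let $\beta(r)$ count the edges of $\partial K$ inside $\Lambda_r$, and let $v(r)=\min(|K\cap\Lambda_r|,|K^c\cap\Lambda_r|)$. Note that $v(r)\to\infty$. Taking $\chi=1_{\Lambda_r}$ gives
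$$\beta(r)\le C|K\cap(\Lambda_{r+1}\setminus\Lambda_{r-1})|+C,$$
and likewise for $K^c$. The isoperimetric inequality in a cube gives $\beta(r)\ge c\,v(r)^{1-1/d}$. So $v(r+1)\ge v(r-1)+c\,v(r-1)^{1-1/d}$ for large $r$. Therefore $v(r)\ge cr^d$ and $cr^{d-1}\le\beta(r)\le Cr^{d-1}$.

Now take $\chi(x)=\chi_0(x/r)$, with $\chi_0$ smooth, compactly supported and equal to $1$ on $[-1,1]^d$. The sum on the right of (3.2) is
$$\frac1r\sum_{a\in A}1_K(a)\,\nabla\chi_0(a/r)\cdot\big(s-M(a)+a\big)+O(r^{d-2}).$$
Divide space into cubes of side $\varepsilon r$, and replace $1_K\nabla\chi_0$ by its mean on each cube. By the Poincaré inequality and the upper bound on $\beta$, this changes the expression by at most $C\varepsilon r^{d-1}$. What remains is $o(r^{d-1})$, since $M$ has flux $s$. For small $\varepsilon$ this contradicts $\beta(r)\ge cr^{d-1}$. ∎

**Lemma 3.3.** *Let $M$ be flexible, and let the finite set $S$ have the same charge as the set of vertices uncovered by $M$. If $\mathbb Z^d-S$ has a perfect matching, then it has one that differs from $M$ in finitely many edges.*

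*Proof.* Delete the edges of $M$ that meet $S$. In $\mathbb Z^d-S$, equally many even and odd vertices are now uncovered. By induction it is enough to find an augmenting path.

Suppose there is none, and take uncovered vertices $a\in A$ and $b\in B$. Working in $\mathbb Z^d-S$, let $K$ be the set of vertices from which a directed path leads to $b$. Let $K'$ be the set of vertices reachable from $a$. These sets are disjoint. If either were finite, it would violate Hall's condition in $\mathbb Z^d-S$. Every edge pointing into $K$ from outside starts in $S$, so the complement of $K$ is a barrier. This is impossible, because finite changes preserve flexibility. ∎

**Lemma 3.4.** *In a maximal state, $M$ is almost surely flexible.*

*Proof.* We may assume that the state is ergodic. By the ergodic theorem, $M$ has flux $s=\mathbb E\,M(0)$. If $|s|_1=1$, then for each $i$ only one of $\pm e_i$ occurs as $M(a)-a$. So $M$ lies in a fixed $d$-regular subgraph. Brègman's inequality [4] then bounds the entropy by
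$$\frac{\ln d!}{2d}\le\frac12\ln\frac{d+1}2<\frac12\ln\frac{2d}e\le\lambda,$$
a contradiction. Now apply Lemma 3.2. ∎

### 3.2. Infinite paths

The union $\Omega$ of two perfect matchings $M,M'$ consists of double edges, finite cycles and two-way infinite paths. We call the infinite paths *strands*, and let $\kappa$ be their number. Direct $M$ from $B$ to $A$ and $M'$ from $A$ to $B$. A pair is then the same thing as $\Omega$ with an orientation of every cycle and strand. Reversing a path exchanges $M$ and $M'$ along it.

A *modification* of $\Omega$ is a $2$-regular spanning multigraph on the edges of $\mathbb Z^d$ that differs from $\Omega$ in finitely many edges. It has the same ends as $\Omega$, possibly paired differently.

**Proposition 3.5.** *If $\nu\ne\nu'$ are ergodic maximal states, then $\kappa=1$ with positive probability under $\nu\times\nu'$.*

*Proof.* Assume that $\kappa\neq1$ almost surely. Let $e$ be an edge at $0$, and let $F$ be a finite matching with no vertex on $e$. For $a\in A$ put
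$$h(a)=1[F+a\subset M\cap M']\,\big(1[e+a\in M]-1[e+a\in M']\big).$$
Write $\nu(F)$ for $\nu(F\subset M)$. Then
$$\mathbb E\,h(0)=\nu(F\cup e)\,\nu'(F)-\nu(F)\,\nu'(F\cup e).$$
If this always vanishes, then $\nu=\nu'$ by induction on $|F|$. Reversing a finite cycle through $0$ preserves the measure and changes the sign of $h(0)$. So only the strands contribute to $\mathbb E\,h(0)$.

*Step 1: averages along strands.* For an end $\xi$, orient its strand towards $\xi$. Let $\delta(\xi)$ be the limiting average of $h$ over the even vertices as we walk towards $\xi$. This number depends only on the unoriented $\Omega$, and is unchanged by modifications.

Moving two steps forward is a translation-equivariant permutation of $A$. It therefore preserves the law of the configuration seen from the current vertex. By Birkhoff's theorem, forward and backward averages exist and agree, so almost surely
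$$\text{the two ends of every strand have opposite values of }\delta.\tag{3.3}$$
Birkhoff's theorem also shows that $\mathbb E\,h(0)=0$ if $\delta$ vanishes identically. We prove that it does, and may assume $\kappa\ge2$.

*Step 2: almost surely, (3.3) holds for every modification.* Reorient each strand by a fair coin, and call the resulting law $\tilde\nu$. The original pair on a cube can be recovered from the new pair and one bit for each path crossing the boundary. So $\tilde\nu$ is maximal. Its null sets are therefore preserved by finite changes, and also by reversing finitely many strands.

Let $\Omega'$ be a modification. After a suitable finite set of edges is removed, $\Omega$ and $\Omega'$ consist of the same complete components and the same finitely many rays. They join these rays in pairs in two ways. The union of two pairings consists of even cycles. So we can label the rays incoming and outgoing in such a way that both pairings join opposite labels. Hence an orientation of $\Omega'$ is reached by reversing finitely many strands and making a finite change. This proves the claim.

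*Step 3: $|\delta|$ is the same on all strands.* First note that reversing finitely many rays preserves flexibility. Indeed, a reversed ray is alternating, so it is a directed path in one of its two directions. It therefore crosses the boundary of a barrier only finitely often, and a barrier after the reversal was also a barrier before it.

Suppose the strands $\gamma_1,\gamma_2$ have different values of $|\delta|$. Delete an edge from each. Orient both halves of $\gamma_1$ away from the cut, and both halves of $\gamma_2$ towards the cut. Each of the two matchings now misses one even and one odd vertex. By Lemmas 3.3 and 3.4, both can be made perfect by finite changes.

Consider the finitely many ends of the strands affected by these operations. Among those with the same $|\delta|$ as $\gamma_1$, the outgoing ends outnumber the incoming ones by two. So some new strand joins ends with different $|\delta|$, contrary to Step 2.

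*Step 4: $\delta=0$.* Let $Q=\{0,1\}^3\times\{0\}^{d-3}$, and put $u=000$, $v=100$, $u'=011$, $v'=111$. Cut two strands and orient all four halves away from the cuts. Now $M$ misses two even vertices and $M'$ misses two odd vertices.

The sets $Q\setminus\{v,v'\}$ and $Q\setminus\{u,u'\}$ have charges $2$ and $-2$. They meet every line parallel to $e_1$ in an interval, so their complements have perfect matchings. By Lemma 3.3, finite changes turn $M$ and $M'$ into perfect matchings of these two complements, respectively. The union then has an outgoing path at each of $u,v,u',v'$, and no vertex at which a path can stop. So these four paths are disjoint infinite rays.

Inside $Q$ we can complete the union in three ways:

| Paths | Double edges |
|---|---|
| $000,100$ and $011,111$ | $\{001,101\}$, $\{010,110\}$ |
| $000,001,011$ and $100,101,111$ | $\{010,110\}$ |
| $000,001,101,111$ and $100,110,010,011$ | none |

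These modifications realize all three pairings of the four rays. By Step 2, any two of the four ends have opposite $\delta$, so all four values are $0$. By Step 3, $\delta$ vanishes identically. ∎

For $d=3$, the next statement also follows from the strict concavity theorem of [5].

**Corollary 3.6.** *Every maximal state has flux $0$. For each $\varepsilon>0$ there is $c>0$ such that at most $e^{(\lambda-c)|\Lambda|}$ patterns on a large cube $\Lambda$ satisfy $|\sum_{a\in A\cap\Lambda}(M(a)-a)|\ge\varepsilon|\Lambda|$.*

*Proof.* Let $\nu$ be ergodic and maximal with flux $s\ne0$, and let $\nu'$ be its image under $x\mapsto-x$. By Proposition 3.5, the invariant event $\kappa=1$ has positive probability. Conditioned on this event, the two-step displacement $M(M'(0))$ has mean $-2s$. Finite cycles contribute $0$ to this mean, by mass transport. So with positive probability the strand has nonzero velocity, and hence only $O(r)$ vertices in $\Lambda_r$. But a unique strand has positive density, by the ergodic theorem. This is a contradiction.

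If the second claim failed, it would fail for one coordinate and one sign of the sum. View a uniform pattern of that kind from a uniform even vertex. As in the proof of the variational principle, a subsequential limit is a state of entropy $\lambda$. Its mean flux is nonzero, which is impossible. ∎

### 3.3. Comparison of limit states

**Proposition 3.7.** *All limit states are equal.*

*Proof.* Suppose that $\nu\neq\nu'$ are limit states, coming from data $(L,\eta,T)$ and $(L',\eta',T')$. Sample $(M,M')$ from $\nu\times\nu'$.For a local function $f$, let $f_r(z,M)$ be the average of its translates by the even vectors in $z+\Lambda_r$. Let $\bar f(M)$ be the almost sure limit of these averages as $r\to\infty$. When $\kappa=1$, let $M^*$ be the matching obtained from $M$ by reversing the strand.

Condition on the ergodic components of $M$ and $M'$. Reversing all finite cycles preserves the conditional measure, being a limit of finite changes. On $\{\kappa=1\}$ it turns $M'$ into $M^*$. So $M^*$ has the same ergodic averages as $M'$. The two components differ with positive probability. By Proposition 3.5, there are therefore $f$ and $\varepsilon>0$ such that
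$$\mathcal E=\{\kappa=1,\ |\bar f(M)-\bar f(M^*)|>3\varepsilon\}$$
has positive probability.

Choose $z_1,\dots,z_4$ independently and uniformly in $A\cap\Lambda_R$. On $\mathcal E$ the strand has positive density. So there is $\alpha>0$ such that for large $R$, with probability at least $3\alpha$, the event $\mathcal E$ holds and the four points lie on the strand in this order.

Take $r$ large, and then $R$ large. The visits of the strand to a fixed neighbourhood of $z_i$ span a number of steps that is tight as $R\to\infty$. The number of steps between two of the $z_i$ tends to infinity in probability. So with probability at least $2\alpha$ the following also hold:

- In the region that determines $f_r(z_1,\cdot)$, all visits of the strand come before $z_2$.
- In the region that determines $f_r(z_3,\cdot)$, all visits come between $z_2$ and $z_4$.
- The averages $f_r(z_1,M)$ and $f_r(z_3,M^*)$ are within $\varepsilon$ of their limits.

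Put $b_2=M'(z_2)$ and $b_4=M'(z_4)$. Delete the edges $z_2b_2$ and $z_4b_4$, and reverse the path from $b_2$ to $z_4$. The new second matching misses $z_2$ and $b_4$. The new first matching misses $b_2$ and $z_4$, and lies in the event
$$\mathcal B=\{|f_r(z_1,\cdot)-f_r(z_3,\cdot)|>\varepsilon\}.$$
For given $z_2,z_4$, this operation is injective.

Confining the reversed path to a very large cube loses little probability. The possibility of performing the operation with an outcome in $\mathcal B$ is then a local event. For large $L,L'$ it has probability at least $\alpha$ on the two tori, where the operation preserves weights. We have $\phi_{L',\eta'}(T',z_2,b_4)\le1$, and both normalizing constants are bounded below. Hence
$$\alpha\le C\,\mathbb E\sum_{b\sim z_2}\nu_{L,\eta}^{T\cup\{b,z_4\}}(\mathcal B).\tag{3.4}$$
The expectation is over the $z_i$ and the translation of $T$, and $C$ does not depend on $r$ or $R$.

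The event $\mathcal B$ is a disjoint union of local configurations, whose number is bounded in terms of $r$. When $b$ and $z_4$ lie outside their support, each has weight $\eta^j\phi_{L,\eta}(W,b,z_4)$ for some $j$ and $W$. By Proposition 2.4(b), we may replace $b$ and $z_4$ in (3.4) by uniform odd and even vertices of the torus. The error tends to $0$ as $R\to\infty$, uniformly in $L$.

After this replacement, the averaged measure is invariant under even translations, has mass at most $1$, and does not depend on $r$ or $R$. Let $\nu''$ be a subsequential limit of these measures. By the mean ergodic theorem, $f_r(z,\cdot)\to\bar f$ in $L^1(\nu'')$ uniformly in $z$. So $\nu''(\mathcal B)\to0$ as $r\to\infty$, uniformly in $z_1,z_3$. Letting $L$, then $R$, then $r$ tend to infinity contradicts (3.4). ∎

We denote the unique limit state by $\nu_\infty$.

## 4. The function $\phi(S)$

In this section, limits are taken along arbitrary sequences with $L\to\infty$ and $\eta\to0$. The sets $T=T_L$ have bounded size.

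**Lemma 4.1.** *Let $S$ be finite, and let the distance of $T$ from the origin tend to infinity. Every local limit of $\nu^{S\cup T}_{L,\eta}$ is supported on flexible perfect matchings of $\mathbb Z^d-S$.*

*Proof.* The limit is supported on perfect matchings of $\mathbb Z^d-S$, since $\eta\to0$. By (3.1), it gives each pattern on a cube $\Lambda$ disjoint from $S$ weight at most $e^{-\lambda|\Lambda|}$. Apply Corollary 3.6 and the Borel–Cantelli lemma to the cubes $rQ$, where $Q$ is a closed rational cube not containing $0$. It follows that almost every matching has flux $0$. Now use Lemma 3.2. ∎

**Proposition 4.2.** *For each neutral $S$ there is a number $\phi(S)$ such that, for a uniform even vector $y$,*
$$\mathbb E_y\,\phi_{L,\eta}\big((S+y)\cup T\big)-\phi(S)\,\phi_{L,\eta}(T)\to0.$$
*In particular, $\phi_{L,\eta}(S)\to\phi(S)$.*

*Proof.* Fix a cube $\Lambda\supset S$. For a matching $M$ covering $\Lambda$, let $\Lambda_M$ be the set of vertices of $\Lambda$ matched within $\Lambda$. Put
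$$X_\Lambda(M)=Z(\Lambda_M-S,0)/Z(\Lambda_M,0).$$
Put $X_\Lambda(M)=0$ if $M$ does not cover $\Lambda$, or if $S\not\subset\Lambda_M$. This is a bounded local function.

Let $T$ be disjoint from $\Lambda$, and group matchings by their edges not inside $\Lambda$. We see that $\int X_\Lambda\,d\nu^T$ is the $\nu^{S\cup T}$-weight of the matchings that are *repairable in $\Lambda$*. These are the matchings that cover $\Lambda\setminus S$, and can be made to cover $\Lambda$ by changing edges inside $\Lambda$.

We claim that whenever $T$ moves away from the origin,
$$\limsup\Big(\phi_{L,\eta}(S\cup T)-\int X_\Lambda\,d\nu^T\Big)\le\varepsilon(\Lambda),\tag{4.1}$$
where $\varepsilon(\Lambda)$ depends only on $S$, $\Lambda$ and the bound on $|T|$, and tends to $0$ as $\Lambda$ grows. Otherwise a diagonal argument gives a local limit of $\nu^{S\cup T}$ that puts positive weight on matchings repairable in no cube. This contradicts Lemmas 4.1 and 3.3.

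Apply (4.1) around the random point $y$, which is far from $T$ with probability tending to $1$. By Proposition 3.7, the average over $y$ of the integral is
$$\phi_{L,\eta}(T)\int X_\Lambda\,d\nu_\infty+o(1).$$
(This is trivial along subsequences on which $\phi_{L,\eta}(T)\to0$.) The integrals $\int X_\Lambda\,d\nu_\infty$ increase with $\Lambda$ and are at most $1$. Their limit is the required $\phi(S)$. The last claim is the case $T=\emptyset$. ∎

**Proposition 4.3.** *There are $\Sigma_0>0$ and an extension of $\phi$ to all finite sets such that, whenever $q(S)+i-j=0$,*
$$\phi_{L,\eta}(S;i,j)\to\phi(S)\,\Sigma_0^{\,i+j}.$$
*Parts (b) and (c) of Theorem 1.3 hold with $\Sigma_0$ in place of $\Sigma$.*

*Proof.* By Proposition 2.4(b), the $i+j$ random vertices may be chosen in $\Lambda_R$ instead of the whole torus. The error tends to $0$ as $R\to\infty$, uniformly in $L$ and $\eta$. For fixed $R$ the resulting average converges, by Proposition 4.2. So $\phi_{L,\eta}(S;i,j)$ has a limit $\psi(S;i,j)$, independent of the sequence. Put $\Sigma_0^2=\psi(\emptyset;1,1)$. This is positive by Proposition 2.4(c).

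In $\phi_{L,\eta}(S;i+1,j+1)$, choose the last even and odd vertices as $a+y$ and $b+y$. Here $a\in A$ and $b\in B$ are uniform in $\Lambda_R$, and $y$ is a uniform even vector of the torus. Again the error vanishes as $R\to\infty$. Apply Proposition 4.2 to $\{a,b\}$, with $T$ consisting of all the other vertices, and then let $R\to\infty$. We get
$$\psi(S;i+1,j+1)=\Sigma_0^2\,\psi(S;i,j).$$
Thus $\phi(S)=\psi(S;i,j)/\Sigma_0^{i+j}$ is well defined, and agrees with the earlier definition on neutral sets. Translation invariance gives $\phi(\{v\})=\Sigma_0$.

Next, choose $i,j$ with $q(S)+i+1-j=0$. Average Proposition 2.4(b) over $i$ even and $j$ odd vertices, and pass to the limit. For every finite nonempty $X\subset A\setminus S$ we get
$$\Big|\frac1{|X|}\sum_{x\in X}\phi(S\cup\{x\})-\Sigma_0\,\phi(S)\Big|\le C_S\,|X|^{1/d-1/2}.$$
So for each $\varepsilon>0$, only finitely many terms differ from $\Sigma_0\phi(S)$ by more than $\varepsilon$. The same holds for odd $x$. This proves (b).

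For (c), use (b) to find $S'$ with $q(S')=q(S)$ and $\phi(S')>0$. Take $\eta=0$, and suppose that $\phi(S)=0$. Then there are sets $T$ of size $|q(S)|$, moving away from the origin, such that $\phi_{L,0}(S\cup T)\to0$ while $\phi_{L,0}(S'\cup T)$ stays bounded below.

By Lemmas 4.1 and 3.3, along a subsequence a $\nu^{S'\cup T}$-weight bounded below consists of matchings that can be turned into perfect matchings of $G_L-(S\cup T)$ by changes inside one fixed cube. This map is boundedly many-to-one, which contradicts $\phi_{L,0}(S\cup T)\to0$. ∎

## 5. Density of the matching measure at zero

It remains to identify $\Sigma_0$. For $\eta>0$ put
$$g_L(\eta)=\int\frac{\eta}{\eta^2+z^2}\,d\rho_{G_L}(z).$$

**Lemma 5.1.** *Let $L\to\infty$, $\eta\to0$ and $N\eta\to\infty$. Then*

*(a) $g_L(\eta)\to\Sigma_0$;*

*(b) $\phi_{L,\eta}(S)\to\phi(S)$ for every finite $S$;*

*(c) $\rho_{G_L}([-\eta,\eta])/(2\eta)\to\Sigma_0/\pi$.*

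*Proof.* (a) Let $Y$ be the number of uncovered even vertices under $\nu^\emptyset_{L,\eta}$. By (2.1), $Y$ is a sum of independent Bernoulli variables, and $\mathbb EY=n\eta\,g_L(\eta)$. Equally many odd vertices are uncovered, so
$$\mathbb EY^2=(n\eta)^2\,\phi_{L,\eta}(\emptyset;1,1)\sim(n\eta\Sigma_0)^2.$$
This tends to infinity, and $\operatorname{Var}Y\le\mathbb EY$. Hence $\mathbb EY\sim n\eta\Sigma_0$.

(b) By symmetry, assume $q=q(S)\ge0$. Let $Y'$ be the number of uncovered odd vertices in the monomer-dimer model on $G_L-S$. It is again a sum of independent Bernoulli variables. By interlacing, $\mathbb EY'=\mathbb EY+O(1)$. Therefore
$$\frac{\phi_{L,\eta}(S;0,q)}{\phi_{L,\eta}(S)}=\frac{\mathbb E\,Y'(Y'-1)\cdots(Y'-q+1)}{(n\eta)^q}\to\Sigma_0^q.$$
Compare this with Proposition 4.3.

(c) Put $\tau_L(E)=\rho_{G_L}(\eta E)/\eta$. Applying (a) to $t\eta$, we get $\int\frac t{t^2+z^2}\,d\tau_L\to\Sigma_0$ for every $t>0$. So the even measures $d\tau_L/(1+z^2)$ have bounded mass. Every limit $\tau$ of them on $\mathbb R\cup\{\infty\}$ satisfies
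$$\int\frac{t(1+z^2)}{t^2+z^2}\,d\tau(z)=\Sigma_0\qquad(t>0).$$
By Stieltjes inversion these values determine an even measure. Hence $d\tau=\frac{\Sigma_0}{\pi}\frac{dz}{1+z^2}$, and (c) follows. ∎

*Proof of Theorems 1.2 and 1.3.* Let $\eta_i\to0$ be positive numbers such that $\pm\eta_i$ are not atoms of $\rho$. By Theorem 2.1(b), we can choose $L_i$ so large that $L_i^d\eta_i\to\infty$ and
$$\rho_{G_{L_i}}([-\eta_i,\eta_i])-\rho([-\eta_i,\eta_i])=o(\eta_i).$$
Lemma 5.1(c) gives $\rho([-\eta_i,\eta_i])/(2\eta_i)\to\Sigma_0/\pi$. By monotonicity, the restriction on atoms can be dropped. So $\Sigma$ exists and equals $\Sigma_0>0$. Theorem 1.3 now follows from Propositions 4.2 and 4.3 and Lemma 5.1(b). ∎

*Proof of Theorem 1.4.* Assume $q=q(S)\ge0$. A matching of $G_L-S$ that misses $k$ even vertices misses $k+q$ odd ones. Counting the choices of these vertices gives
$$\frac{Z(G_L-S,x/N)}{Z(G_L,0)}=\sum_{k\ge0}\frac{(x/2)^{2k+q}}{k!\,(k+q)!}\,\phi_{L,0}(S;k,k+q).$$
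The last factor is at most $1$, and tends to $\phi(S)\Sigma^{2k+q}$. This proves (1.1).

The roots of $Z(G,\cdot)$ are $i$ times those of $\mu(G,\cdot)$. Since $\phi(S)>0$ and the positive zeros of $J_q$ are simple, Hurwitz's theorem gives $Nz_k\to j_{q,k}/\Sigma$ for each fixed $k$.

Now let $k\to\infty$ with $k=o(N)$, and fix $0<\varepsilon<1$. Apply Lemma 5.1(c) with $\eta=(1\pm\varepsilon)\pi k/(\Sigma N)$. By interlacing, $\mu(G_L-S,x)$ has $(1\pm\varepsilon+o(1))k$ roots in $(0,\eta]$. So $z_k\sim\pi k/(\Sigma N)\sim j_{q,k}/(\Sigma N)$. Every sequence $k=o(N)$ has a subsequence that is constant or tends to infinity, so the proof is complete. ∎
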